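# Near-optimal approximation of elliptic solution operators in polytopes of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For elliptic problems with analytic data, $hp$ finite elements reach accuracy $\varepsilon=e^{-L}$ with $O(L^3)$ unknowns in polygons and $O(L^5)$ in polyhedra. We show that $O(L^d(\log L)^{d-1})$ unknowns suffice in every Lipschitz polytope of every dimension $d\ge2$, uniformly over piecewise analytic coefficients and sources. The approximation spaces are explicit and conforming. The exponent $d$ is optimal, and for $d=2$ so is the factor $\log L$. The proof rests on a new regularity theorem: in logarithmic coordinates, solutions are analytic in sectors rather than strips. We also determine, up to logarithms, the size of a DeepONet approximating the coefficient-to-solution map on a ball of $W^{m,\infty}$. It is $\varepsilon^{-d/m}$.

## 1. Introduction

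### 1.1 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polytope with Lipschitz boundary, and consider
$$-\nabla\cdot(A\nabla u)=f,\qquad u\in H_0^1(\Omega).\tag{1}$$
We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and measure errors in $\|\nabla\cdot\|$. Throughout, $\varepsilon$ is small and $L=\log(1/\varepsilon)$.

Let $\mathcal T$ be a conforming triangulation of $\Omega$ whose simplices have diameter at most $\kappa h$ and contain balls of radius $h/\kappa$, where $h\le1$. For a fixed triangulation we take $h=1$. Small $h$ is needed only for Theorem 3(b).

For $R\ge2$, let $\mathcal D$ be the set of real pairs $(A,f)$ such that:

- $A$ is symmetric and $R^{-1}\mathrm{Id}\le A\le R\,\mathrm{Id}$;
- for each $K\in\mathcal T$, the restrictions $A|_K$ and $f|_K$ extend holomorphically to the complex $h/R$-neighbourhood of $K$, with norm at most $R$.

Jumps between simplices are allowed. Let $\mathcal U$ be the corresponding set of solutions. Let $N(\varepsilon)$ be the least dimension of a subspace of $H^1_0(\Omega)$ that approximates all of $\mathcal U$ within $\varepsilon$.

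Constants $c,C>0$ depend on $\Omega,\kappa,R$, and on $m$ and $f$ where these are fixed. The symbol $C_h$ stands for $Ch^{-C}$.

### 1.2 Previous results

Weighted analytic regularity in dimensions two and three is due to Babuška and Guo and to Costabel, Dauge and Nicaise; see [2, 6]. It yields the $hp$ rates $\exp(-cN^{1/3})$ in polygons [10] and $\exp(-cN^{1/5})$ in polyhedra [3, 18]. These are the best bounds I know for the Kolmogorov widths of such solution sets, and they are the ones used in recent work [13, 17]. In arbitrary dimension, isotropic weighted regularity of finite order is proved in [4].

Faster rates are known for planar analytic functions with branch points. Nakatsukasa and Trefethen [16] obtain near-exponential convergence by continuing such functions along logarithmic spirals, and apply this to planar Laplace problems. Their analysis uses one complex variable.

Marcati and Schwab [13] bound the size of DeepONets for the coefficient-to-solution map. For analytic coefficients they obtain $O(L^8)$ in polygons and $O(L^{15})$ in axiparallel polyhedra. For $W^{m,\infty}$ coefficients in polygons they obtain $O(\varepsilon^{-6/m})$.

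Li and Zhang [12] recently showed that holomorphic maps preserve algebraic decay of widths, up to an arbitrarily small loss. Combined with the network of [13], this gives size $\varepsilon^{-3d/m-o(1)}$ with an abstract decoder. They also showed that holomorphy alone cannot give any bound $\exp(-cN^\beta)$ in the analytic case.

### 1.3 New results

Let $\lambda_v$ be the piecewise affine hat function of a vertex $v$ of $\mathcal T$. Each ordering $v_0,\dots,v_d$ of the vertices of a simplex $K$ defines a *chamber*
$$\sigma=\{x\in K:\lambda_{v_0}\ge\dots\ge\lambda_{v_d}\}.$$
The chambers are the simplices of the barycentric subdivision. On $\sigma$ put
$$t_i=\frac{\lambda_{v_i}}{\lambda_{v_{i-1}}}\ \ (1\le i\le d),\qquad \tau_i=-\log t_i\ \ (i<d),\qquad t=t_d.$$
We use the coordinates $y=(\tau,t)\in\mathcal Q=[0,\infty)^{d-1}\times[0,1]$, and write $|\tau|=\sum_i\tau_i$.

**Theorem 1 (sectorial analyticity).** *For every $u\in\mathcal U$, on every chamber, and for all $\alpha$ and $k$,*
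$$|\partial_\tau^\alpha\partial_t^ku|\le C_h\,e^{C|\tau|}\,C^{|\alpha|+k}\,\alpha!\,k!\,\prod_{i<d}(1+\tau_i)^{-\alpha_i}.$$

Classical weighted analyticity corresponds to a constant radius of convergence in $\tau_i$. Here the radius grows linearly with $\tau_i$. This allows $O(\log L)$ mesh layers in place of $O(L)$.

Call $[0,1],[1,2],[2,4],\dots$ the *dyadic intervals*. For $p\ge2$ and $J=\lceil\log_2p\rceil$, let $\mathbb S_p$ consist of the continuous functions on $[0,\infty)$ that are polynomials of degree at most $p$ on each dyadic interval and are constant on $[2^J,\infty)$. With $\mathbb P_p$ the polynomials of degree at most $p$, set
$$Y_p=\{w\in H^1_0(\Omega): w|_\sigma\in\mathbb S_p^{\otimes(d-1)}\otimes\mathbb P_p\text{ in the coordinates }y,\text{ for every }\sigma\}.$$
This space depends only on $\mathcal T$ and $p$, and $\dim Y_p\le Ch^{-d}p^d(\log p)^{d-1}$.

For fixed $f$, let $\mathcal S(a)$ be the solution of (1) with $A=a\,\mathrm{Id}$, and let $\mathcal K^\omega=\{a:(a\,\mathrm{Id},f)\in\mathcal D\}$.

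**Theorem 2 (approximation).**

*(a) Every $u\in\mathcal U$ satisfies $\inf_{w\in Y_p}\|\nabla(u-w)\|\le C_he^{-cp}$. Hence, for fixed $\mathcal T$,*
$$N(\varepsilon)\le CL^d(\log L)^{d-1}.$$

*(b) Fix $\mathcal T$ and $f\neq0$ with $(\mathrm{Id},f)\in\mathcal D$. If a map approximates $\mathcal S$ within $\varepsilon$ on $\mathcal K^\omega$ and factors through a continuous map $\mathcal K^\omega\to\mathbb R^N$, then $N\ge cL^d$. In particular, $N(\varepsilon)\ge cL^d$.*

*(c) Every polygon has a triangulation for which, for all sufficiently large $R$,*
$$cL^2\log L\le N(\varepsilon)\le CL^2\log L.$$

By Céa's lemma, the Galerkin method in $Y_p$ attains the rate in (a).

A *DeepONet* is a map
$$a\mapsto\sum_{i=1}^N\mathcal B_i\big(a(x_1),\dots,a(x_M)\big)\,\varphi_i .$$
The points $x_j$ are its sensors. As in [13], the branch $\mathcal B$ is a feedforward ReLU network, and the trunk $(\varphi_i)\in H_0^1(\Omega)^N$ is a feedforward network with ReLU and $\mathrm{ReLU}^2$ layers. The size is the total number of nonzero weights and biases.

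**Theorem 3 (neural operators).**

*(a) In the setting of Theorem 2(b), some DeepONet approximates $\mathcal S$ within $\varepsilon$ on $\mathcal K^\omega$ with*
$$M\le CL^d,\qquad N\le CL^d(\log L)^{d-1},\qquad \text{size}\le CL^{2d+1}(\log L)^{2d-2}.$$
*Every DeepONet with this accuracy has $M,N\ge cL^d$.*

*(b) Let $m\ge1$ be an integer, $0\ne f\in H^{m-1}(\Omega)$, and $\mathcal K^m=\{a\ge R^{-1}:\|a\|_{W^{m,\infty}(\Omega)}\le R\}$. The least size $s(\varepsilon)$ of a DeepONet approximating $\mathcal S$ within $\varepsilon$ on $\mathcal K^m$ satisfies*
$$c\,\varepsilon^{-d/m}\le s(\varepsilon)\le C\,\varepsilon^{-d/m}L^{2d+4}.$$

I do not determine the exact power of $\log L$ for $d\ge3$ or for scalar coefficients, and I do not claim that the total size in Theorem 3(a) is optimal. As in [13], training is not considered.

### 1.4 Tools

The main device is a commuting family of piecewise projective maps that preserves every face of $\mathcal T$. Complexifying it is in the spirit of dilation analyticity [1]. We combine it with the nested-set technique of Morrey and Nirenberg [15].

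We use two classical estimates: the global De Giorgi–Nash estimate [8, Theorem 8.29] and Meyers' estimate on Lipschitz domains [9]. They give $\gamma\in(0,1)$, independent of $h$, such that
$$\|u\|_{C^\gamma(\overline\Omega)}+\|\nabla u\|_{L^{2+\gamma}(\Omega)}\le C\qquad(u\in\mathcal U).\tag{2}$$
In particular, $\|\nabla u\|_{L^2(X)}\le C|X|^c$ for measurable $X\subset\Omega$. We also use that $u$ is real analytic in each open simplex.

## 2. Energy estimates

We identify simplices with their vertex sets. For a real vector $z=(z_v)$, define
$$q_z(x)=\sum_ve^{z_v}\lambda_v(x),\qquad \Phi_z(x)=q_z(x)^{-1}\sum_ve^{z_v}\lambda_v(x)\,v .$$
Then $\lambda_v\circ\Phi_z=e^{z_v}\lambda_v/q_z$ and $\Phi_z\circ\Phi_{z'}=\Phi_{z+z'}$. Each $\Phi_z$ is a bi-Lipschitz homeomorphism of $\overline\Omega$ preserving every face, so composition with it preserves $H_0^1(\Omega)$. The generators
$$V_v=\lambda_v(x)\,(v-x)\cdot\nabla$$
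commute and satisfy
$$\sum_vV_v=0,\qquad V_v\log(\lambda_{v'}/\lambda_{v''})=\delta_{vv'}-\delta_{vv''}.\tag{3}$$

On a simplex $K$, every vector satisfies $\xi=\sum_{v\in K}((v-x)\cdot\xi)\nabla\lambda_v$. Together with $(V_vw)\circ\Phi_z=V_v(w\circ\Phi_z)$, this gives
$$(\nabla w)\circ\Phi_z=q_z\,G_z\nabla(w\circ\Phi_z),\qquad G_z\xi=\sum_{v\in K}e^{-z_v}\big((v-x)\cdot\xi\big)\nabla\lambda_v .$$
The Jacobian of the projective map $\Phi_z|_K$ is $J_z=q_z^{-d-1}\prod_{v\in K}e^{z_v}$. Therefore $u_z=u\circ\Phi_z$ satisfies
$$\int_\Omega J_zq_z^2\,A(\Phi_z)G_z\nabla u_z\cdot G_z\nabla w=\int_\Omega J_zf(\Phi_z)\,w\qquad(w\in H^1_0(\Omega)).\tag{4}$$

**Lemma 4.** *For $u\in\mathcal U$ and every multi-index $\alpha$, we have $V^\alpha u\in H^1_0(\Omega)$ and $\|\nabla V^\alpha u\|\le C^{|\alpha|+1}\alpha!$.*

*Proof.* For complex $z$ with $|z|_\infty\le c$, we have $|\Phi_z(x)-x|\le Ch|z|_\infty$. The coefficient and source in (4) thus extend to bounded holomorphic functions of $z$ with values in $L^\infty$. The coefficient equals $A+O(|z|_\infty)$.

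For small $c$, the Lax–Milgram lemma gives a bounded holomorphic $H_0^1$-valued solution, equal to $u_z$ for real $z$. Its derivative $\partial_z^\alpha$ at $0$ equals $V^\alpha u$ in each open simplex. Apply Cauchy's estimate. ∎

We now enlarge the radius of analyticity in the direction normal to a face. Fix $K_0\in\mathcal T$ and $F\subset K_0$ with $1\le|F|\le d-1$. Put
$$V_F=\sum_{v\in F}V_v,\qquad m_F=\min_{v\in F}\lambda_v,\qquad M_F=\max_{v\notin F}\lambda_v,\qquad \tau_F=\log\frac{m_F}{M_F}.$$
The set $\{\tau_F>0\}$ lies in the simplices containing $F$. For $T\geq1$, use the $d+2$ commuting fields
$$Z_0=TV_F,\qquad Z_v=V_v\quad(v\in K_0).$$

**Lemma 5.** *There is a constant $T_0\ge1$ such that, for $u\in\mathcal U$, $T\ge T_0$, $n\ge1$ and $|\alpha|\le n$,*
$$\|\nabla Z^\alpha u\|_{L^2(\{2T<\tau_F<3T\})}\le Ce^T(Cn)^{|\alpha|}.$$

*Proof.* For $0\le k\le n$, let $S_k=\{T+kT/n<\tau_F<4T-kT/n\}$. On $S_0$ define the pointwise norm
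$$|\xi|_*=|\xi|+e^{T/4}h^{-1}\sum_{v\in F}|(v-x)\cdot\xi| .$$

*Step 1: the differentiated equation.* In (4), take $z=s\mathbf 1_F+\sum_{v\in K_0}\zeta_ve_v$ with $s=T\zeta_0$. Then $\partial_\zeta^\alpha u_z|_{\zeta=0}=Z^\alpha u$.

Let $\zeta$ be complex with $|\zeta|_\infty\le c_0\le1/4$. On $S_0$ we have $\lambda_v\le e^{-T}$ for $v\notin F$. Hence
$$\tilde q:=e^{-s}q_z=1+O(c_0+e^{-T/2}),\qquad \Phi_z(x)=x+O\big(h(c_0+e^{-T/2})\big).$$
For small $c_0$ and large $T_0$, the functions $\tilde q^{-1}$, $A(\Phi_z)$ and $f(\Phi_z)$ are therefore holomorphic in $\zeta$ and bounded on $S_0$.

Multiply (4) by $e^{-s(|F|+1-d)}$. This factor is the same on all simplices containing $F$. For real $\zeta$ and $w\in H^1_0(\Omega)$ vanishing outside $S_0$, we obtain $\int b_\zeta(\nabla u_z,\nabla w)=\int g_\zeta w$, where on $K$
$$b_\zeta(\xi,\xi')=\pi_\zeta\,\tilde q^{1-d}A(\Phi_z)G_z\xi\cdot G_z\xi',\qquad g_\zeta=\pi_\zeta\, e^{-2s}\tilde q^{-d-1}f(\Phi_z),$$
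and $\pi_\zeta=\prod_{v\in K\cap K_0}e^{\zeta_v}$. On the complex polydisc $|s|\le T/4$, so
$$|b_\zeta(\xi,\xi')|\le C|\xi|_*|\xi'|_*,\qquad |g_\zeta|\le Ce^{T/2}.$$
Differentiate at $\zeta=0$ and use Cauchy's estimate, Poincaré's inequality and $\binom\alpha\beta\beta!\le n^{|\beta|}$. This gives
$$\Big|\int A\nabla Z^\alpha u\cdot\nabla w\Big|\le Ce^T(Cn)^{|\alpha|}\|\nabla w\|+\sum_{0\ne\beta\le\alpha}(Cn)^{|\beta|}\int|\nabla Z^{\alpha-\beta}u|_*\,|\nabla w|_* .\tag{5}$$

*Step 2: pointwise inequalities on $S_0$.* By (3), $V_F=-\sum_{v\notin F}V_v$. So if $\alpha_0\ge1$,
$$|Z^\alpha u|\le CThM_F\,|\nabla Z^{\alpha-e_0}u|.\tag{6}$$
For $v\in F$ we have $(v-x)\cdot\nabla Z^\alpha u=\lambda_v^{-1}Z^{\alpha+e_v}u$ and $M_F/\lambda_v\le e^{-T}$. Applying (6) to $\alpha+e_v$ gives, for $\alpha_0\ge1$,
$$|\nabla Z^\alpha u|_*\le|\nabla Z^\alpha u|+CTe^{-3T/4}\sum_{v\in F}|\nabla Z^{\alpha+e_v-e_0}u|.\tag{7}$$
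All multi-indices on the right have length $|\alpha|$, and $Te^{-3T/4}$ is bounded. Thus the large weight in $|\cdot|_*$ costs nothing.

Also, $|\nabla\tau_F|\le C/(hM_F)$, and (3) gives $|(v-x)\cdot\nabla\tau_F|\le1/m_F$ for $v\in F$. Hence
$$|\nabla\tau_F|_*\le C/(hM_F).\tag{8}$$

*Step 3: iteration.* For $1\le k\le n$, let $\chi_k$ be the piecewise linear function of $\tau_F$ that equals $1$ on $S_k$, vanishes outside $S_{k-1}$, and has slope $\pm n/T$ in between. Let $\chi_0$ be the indicator of $S_0$. Set
$$E_k=\max_{|\alpha|=k}\big\|\chi_k|\nabla Z^\alpha u|_*\big\|,\qquad E_k'=\max_{|\alpha|=k}\|\chi_k\nabla Z^\alpha u\|,$$
and, with a sufficiently large constant $C_0$,
$$P_k=e^T(C_0n)^k+\sum_{j=1}^k(C_0n)^jE_{k-j}.$$

Let $|\alpha|=k$. If $\alpha_0=0$, Lemma 4 gives $\|\chi_k|\nabla Z^\alpha u|_*\|\le CP_k$. Using (7) for the other multi-indices, we get
$$E_k\le C(E_k'+P_k).\tag{9}$$
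If $\alpha_0\ge1$, the factors $T$ and $hM_F$ cancel between (6), (8) and the slope of $\chi_k$:
$$\big\||\nabla\chi_k|_*\,Z^\alpha u\big\|\le CnE_{k-1}.\tag{10}$$

Take $w=\chi_k^2Z^\alpha u$. By (10), $w\in H^1(K)$ for every $K$. Off the $(d-2)$-skeleton we have $M_F>0$, so $\chi_k$ is locally Lipschitz there. The traces of $w$ therefore agree on interior facets and vanish on boundary facets, and $w\in H_0^1(\Omega)$.

By (10), $\||\nabla w|_*\|\le E_k+CnE_{k-1}$ and
$$\int A\nabla Z^\alpha u\cdot\nabla w\ge R^{-1}\|\chi_k\nabla Z^\alpha u\|^2-CnE_kE_{k-1}.$$
In (5), there are at most $(d+2)^j$ indices $\beta$ of length $j$, and $\chi_{k-j}=1$ on $S_{k-1}$. Hence
$$(E_k')^2\le CP_k(E_k+P_k).$$
With (9), this gives $E_k\le C_1P_k$ for $0\le k\le n$.

Choose $C_2$ so that $2C_1\sum_{j\ge1}(C_0/C_2)^j\le1$. Induction gives $E_k\le2C_1e^T(C_2n)^k$. Every $\chi_k$ equals $1$ on $S_n$, so the lemma follows. ∎

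## 3. Proof of Theorem 1

Fix a chamber of $K_0$ and put $\rho_j=t_1\cdots t_j$. Then $1\ge\rho_1\ge\dots\ge\rho_d\ge0$ and
$$x=\frac{v_0+\sum_j\rho_jv_j}{1+\sum_j\rho_j}.$$
After scaling by $h$, the chart $\rho\mapsto x$ is uniformly bi-Lipschitz and analytic. We have
$$\rho_j\partial_{\rho_j}=t_j\partial_{t_j}-t_{j+1}\partial_{t_{j+1}},\qquad t_j\partial_{t_j}=\sum_{k\ge j}\rho_k\partial_{\rho_k},$$
with the term involving $t_{d+1}$ omitted. Consequently,
$$dx\simeq h^d\prod_{i<d}t_i^{\,d+1-i}\,dy,\qquad h|\nabla w|\simeq\sum_{j<d}\rho_j^{-1}|\partial_{\tau_j}w|+\rho_{d-1}^{-1}|\partial_tw|.\tag{11}$$
Let $F_i=\{v_0,\dots,v_{i-1}\}$. On the chamber, $\tau_{F_i}=\tau_i$ for $i<d$. By (3), $V_{F_i}=\partial_{\tau_i}$ for $i<d$, and $\sum_{v\in F_d}V_v=-t\partial_t$.

**Derivatives in $\tau$.** On $B=(\tau+[0,1]^{d-1})\times(0,1)$, use the elementary inequality
$$\sup_B|w|\le\sum_{\beta\in\{0,1\}^d}\|\partial_y^\beta w\|_{L^2(B,dy)}.$$
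By (11), passing from $dy$ to $dx$ costs a factor $C_he^{C|\tau|}$, and $|\partial_{y_j}w|\le C|\nabla w|$. Lemma 4 therefore gives
$$|\partial_\tau^\alpha u|+|t\partial_t\partial_\tau^\alpha u|\le C_he^{C|\tau|}C^{|\alpha|}\alpha!.\tag{12}$$

Now take $w=\partial_{\tau_i}^ku$ with $k\ge1$. Each $\partial_y^\beta w$ is a first derivative in $y$ of some $\partial_{\tau_i}^{k-1}\partial_\tau^{\alpha}u$ with $|\alpha|\le d$. If $\tau_i\ge2T_0$, apply Lemma 5 with $F=F_i$, $T=\tau_i/2$ and $n=k+d$, writing $\partial_{\tau_i}^{k-1}=T^{1-k}Z_0^{k-1}$. Otherwise use (12). In both cases,
$$|\partial_{\tau_i}^ku|\le C_he^{C|\tau|}C^kk!\,(1+\tau_i)^{-k}.\tag{13}$$

**Derivatives in $t$.** In the coordinates $y$, the fields $W_j=\rho_{d-1}\partial_{\rho_j}$ have coefficients that are polynomials in $t_1,\dots,t_d$. Only two of them involve $\partial_t$, namely $W_{d-1}=-\partial_{\tau_{d-1}}-t\partial_t$ and $W_d=\partial_t$. Moreover,
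$$\rho_{d-1}^2\partial_{\rho_j}\partial_{\rho_k}=W_jW_k-\delta_{j,d-1}W_k .$$
Write (1) in the chart $\rho$ and multiply by $h^2\rho_{d-1}^2$. Up to sign, the coefficient of $\partial_t^2$ is a uniformly positive quadratic form evaluated at $(0,\dots,0,-t,1)$. Dividing by it gives
$$\partial_t^2u=\sum_{|\beta|\le2,\ \beta_d\le1}c_\beta\,\partial_y^\beta u+g .$$
The $c_\beta$ and $g$ are holomorphic and uniformly bounded in a polydisc of fixed radius about each point of $\mathcal Q$.

The linear Cauchy–Kovalevskaya theorem [11, §9.4] says the following. If $g$ and the Cauchy data are holomorphic and bounded by $H$ in a polydisc of fixed radius, then the solution is holomorphic and bounded by $CH$ in a polydisc of radius $\delta$. Here $C$ and $\delta\in(0,1)$ do not depend on $H$.

Apply this at $(\tau^*,t^*)$ with $t^*\in[\delta/2,1]$. By (12), we may take $H=C_he^{C|\tau^*|}$. The resulting solution agrees with $u$ for real $t>0$, because $u$ is analytic in the open simplex. Hence $u$ is analytic up to $t=0$, and
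$$|\partial_t^ku|\le C_he^{C|\tau|}C^kk!\qquad\text{on }\mathcal Q.\tag{14}$$

**Mixed derivatives.** We use Bernstein's argument for separately analytic functions. A *dyadic box* is a product of $d-1$ dyadic intervals and $[0,1]$. Rescale such a box to $[-1,1]^d$, and let $T$ be the largest endpoint of its intervals. By (13) and (14), all pure derivatives of order $k$ are bounded by $C_he^{CT}C^kk!$.

Let $I_p$ denote tensor Chebyshev–Lobatto interpolation of degree $p$ on the box. Interpolation in any one variable has error at most $C_he^{CT}e^{-cp}$, and its Lebesgue constant is $O(p)$. Telescoping over the variables gives $\|u-I_pu\|_\infty\le C_he^{CT}e^{-cp}$.

On the product of Bernstein ellipses with parameter $\varrho>1$, a polynomial of coordinate degree $p$ is at most $\varrho^{dp}$ times its maximum on the cube. So for a fixed $\varrho$ close to $1$, the series $\sum_p(I_{p+1}-I_p)u$ converges there. It extends $u$ holomorphically, with
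$$|u|\le C_he^{CT},\qquad |u-I_pu|\le C_he^{CT}e^{-cp}.\tag{15}$$
At every point of the original box, the $i$-th side has length comparable to $1+\tau_i$, and $T\le 1+2|\tau|$. Cauchy's estimate now proves Theorem 1. ∎

## 4. Proof of Theorem 2(a)

We may assume that $p$ is large. Let $T$ be a power of two with $c_1p/2<T\le c_1p$, where $c_1\le1/2$ is small. For $g\in C([0,\infty])$, define $\mathcal Ig\in\mathbb S_p$ as follows:

- on each dyadic interval in $[0,T]$, it is the Chebyshev–Lobatto interpolant of degree $p$;
- on $[T,2T]$, it is linear from $g(T)$ to $g(\infty)$;
- on $[2T,\infty)$, it equals $g(\infty)$.

This operator preserves constants. By the bound on the Lebesgue constant and Markov's inequality,
$$|\mathcal Ig(\tau)|+p^{-2}|(\mathcal Ig)'(\tau)|\le Cp\sup_{\tau'\ge\tau/2-1}|g(\tau')|.\tag{16}$$
On each chamber, define $Iu$ by applying $\mathcal I$ in each $\tau_i$ and Chebyshev–Lobatto interpolation in $t$. The values at infinity exist by (2).

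On $\{\max_i\tau_i\le T\}$, estimates (11) and (15) give
$$|\nabla(u-Iu)|\le C_he^{CT-cp}\le C_he^{-cp/2},$$
provided $c_1$ is small.

The remaining set $X=\{\max_i\tau_i>T\}$ has volume at most $Ce^{-T}$, so $\|\nabla u\|_{L^2(X)}\le Ce^{-cT}$ by (2). It remains to bound $\nabla Iu$ there.

By (16), $|\partial_{y_j}Iu|\le Cp^{d+2}$ for all $j$. The function $u^0=u|_{\tau_{d-1}=\infty}$ is independent of $y_{d-1}$ and $y_d$, and so is $Iu^0$. By (2), $|u-u^0|\le Ce^{-\gamma\tau_{d-1}}$. Applying (16) to $u-u^0$ gives
$$|\partial_{y_j}Iu|\le Cp^{d+2}e^{-\gamma\tau_{d-1}/2}\qquad(j=d-1,\ d).$$
Finally, (11) implies
$$|\nabla w|^2dx\le Ce^{-|\tau|}\Big(\sum_{j\le d-2}|\partial_{y_j}w|^2+e^{\tau_{d-1}}\sum_{j\ge d-1}|\partial_{y_j}w|^2\Big)dy .$$
Hence
$$\|\nabla Iu\|^2_{L^2(X)}\le C_hp^{2d+4}\int_{\max_i\tau_i>T}e^{-\gamma|\tau|}d\tau\le C_hp^{2d+4}e^{-\gamma T}.$$
Thus $Iu$ is in $H^1$ on each chamber, and the total error is at most $C_he^{-cp}$.

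It remains to check conformity. The facets of a chamber are $\{t_i=1\}$ for $1\le i\le d$ and $\{t_d=0\}$. The $t_i$ are ratios of the ordered values of the hat functions, so adjacent chambers induce the same coordinates on their common facet. Our univariate operators interpolate at the endpoints. The trace of $Iu$ on a facet is therefore determined by the trace of $u$, in the same way from both sides, and it vanishes on $\partial\Omega$. So $Iu\in Y_p$. ∎

## 5. Lower bounds

### 5.1 Proof of Theorem 2(b)

We use the Borsuk–Ulam argument of [7]. Let $u_0=\mathcal S(1)\neq0$. Choose Cartesian coordinates so that $0$ is interior to a simplex and $\partial_1u_0(0)\ne0$.

Let $\mathcal P_n$ be the polynomials of degree at most $n$ that vanish on $\{x_1=0\}$. Then $\dim\mathcal P_n\ge cn^d$. For $g\in\mathcal P_n$ put
$$\Lambda g=\nabla\cdot(g\nabla u_0)=\nabla u_0\cdot\nabla g+g\Delta u_0 .$$
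Integrating along the flow of $\nabla u_0$ from $\{x_1=0\}$ gives
$$\|g\|_{L^\infty(B')}\le C\|\Lambda g\|_{L^\infty(B)}$$
for fixed small balls $B'\subset B$ centred at $0$.

Normalize $\|g\|_{L^\infty(B')}=1$. On any fixed bounded complex set, $g$ and its first two derivatives are at most $C^n$. So $\Lambda g$ has Lipschitz constant at most $C^n$ on $2B$, and modulus at least $c$ somewhere in $B$. Testing with a bump of radius $C^{-n}$ gives $\|\Lambda g\|_{H^{-1}}\ge C^{-n}$, after enlarging $C$.

For $\delta=C_1^{-n}$ with $C_1$ large, we have $1\pm\delta g\in\mathcal K^\omega$. The Neumann series gives
$$\mathcal S(1+\delta g)-\mathcal S(1-\delta g)=2\delta(-\Delta)^{-1}\Lambda g+O(\delta^2C^{2n}).$$
This difference has norm at least $C_2^{-n}$.

If $N<\dim\mathcal P_n$, the Borsuk–Ulam theorem shows that any continuous map into $\mathbb R^N$ takes equal values at some such pair $1\pm\delta g$. Then $2\varepsilon\ge C_2^{-n}$. Taking $n=\lfloor cL\rfloor$ proves $N\ge cL^d$.

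The bound on $N(\varepsilon)$ follows by composing $\mathcal S$ with an orthogonal projection. The last assertion of Theorem 3(a) follows by factoring through the sensors or the branch outputs. ∎

### 5.2 Proof of Theorem 2(c)

Only the lower bound remains. At a vertex of the convex hull of $\Omega$, choose affine coordinates such that
$$\Omega\cap\{x_1+x_2<4\}=\{x_1>0,\ x_2>0,\ x_1+x_2<4\}.$$
Take a triangulation resolving the lines $x_1+x_2=2$ and $x_1+x_2=3$. Let $\chi$ be the $C^1$ function of $x_1+x_2$ that is $1$ below $2$, cubic on $[2,3]$, and $0$ above $3$.

For integers $k\ge1$, $\nu\in[2,4]$ and $s\in[\frac12,1]$, put
$$w_{k,\nu,s}=\operatorname{Im}\,(x_1+se^{i\pi/\nu}x_2)^{k\nu}.$$
This function vanishes on both sides of the corner. It is harmonic after a linear change of variables, so it solves a homogeneous equation with a constant matrix $A_{\nu,s}$, uniformly elliptic in $\nu$ and $s$.

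The source $-\nabla\cdot(A_{\nu,s}\nabla(\chi w_{k,\nu,s}))$ is supported in the trapezoid $2\le x_1+x_2\le3$. It extends holomorphically to a fixed neighbourhood of that trapezoid, with bound $C^k$. Hence $C^{-k}\chi w_{k,\nu,s}\in\mathcal U$ when $R$ is large.

Suppose that $Y$ approximates $\mathcal U$ within $\varepsilon\le 1$. Put $\xi=x_2/x_1$ and $D=\{0<x_1<1,\ 0<\xi<1/100\}$, with area element $x_1\,dx_1d\xi$. Let $P$ be the orthogonal projection in complex $L^2(D)$ onto the orthogonal complement of $Y|_D$. On $D$,
$$w_{k,\nu,s}=\sum_{j\ge1}\binom{k\nu}{j}\sin(j\pi/\nu)\,s^j\,x_1^{k\nu}\xi^j .$$
As an $L^2(D)$-valued function, this is holomorphic for $|\nu-3|<2$ and $|s|<2$, with norm at most $C^k$. For the real parameters above, $\|Pw_{k,\nu,s}\|_{L^2(D)}\le C^k\varepsilon$.

Apply the two-constants theorem in each variable. It gives $\theta>0$, independent of $k$, such that
$$\|Pw_{k,\nu,s}\|_{L^2(D)}\le C^k\varepsilon^\theta\qquad(|\nu-3|\le\tfrac32,\ |s|\le1).$$
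Take $\nu\in e^{i/10}[2,4]$. Then $|\sin(j\pi/\nu)|\ge c$. Also $|k\nu-l|\ge l\sin\frac1{10}$ for $l\geq1$, so $|\binom{k\nu}j|\ge C^{-j}$. Cauchy's estimate in $s$, for $1\le k\le n$, gives
$$\|P(x_1^\mu\xi^j)\|_{L^2(D)}\le C^n\varepsilon^\theta\qquad(\mu\in e^{i/10}[2,4n],\ 1\le j\le n).\tag{17}$$

Choose $\mu_l=e^{i/10}(3e^{l/n}-1)$ for integers $0\le l\le n\log n$. By Cauchy's determinant formula, the distance in $L^2((0,1),x\,dx)$ from $x^{\mu_l}$ to the span of the other $x^{\mu_{l'}}$ equals
$$\frac1{\sqrt{2\operatorname{Re}\mu_l+2}}\prod_{l'\ne l}\frac{|\mu_l-\mu_{l'}|}{|\mu_l+\bar\mu_{l'}+2|}\ \ge\ \frac c{\sqrt n}\prod_{j\ge1}\tanh^2\frac j{2n}\ \ge\ C^{-n}.$$
The last step uses $\int_0^\infty|\log\tanh x|\,dx<\infty$. Likewise, each $\xi^j$ with $1\le j\le n$ has distance at least $C^{-n}$ from the span of the others in $L^2(0,1/100)$. Taking tensor products of the dual bases gives
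$$\Big\|\sum_{l,j}c_{lj}\,x_1^{\mu_l}\xi^j\Big\|_{L^2(D)}\ge C^{-n}\max_{l,j}|c_{lj}|.$$

If $\dim Y<n^2\log n$, some nonzero combination is orthogonal to $Y|_D$, and so is fixed by $P$. Comparison with (17) gives $\varepsilon\ge C^{-n}$. Taking $n=\lfloor cL\rfloor$ completes the proof. ∎

### 5.3 The lower bound in Theorem 3(b)

Let $u_0=\mathcal S(1)$, and fix $0\ne\phi\in C_c^\infty((0,1)^d)$. Choose a Lebesgue point of $\nabla u_0$ with value $\xi\ne0$. For a small fixed $\delta$, choose a cube $Q\subset\Omega$ with $\int_Q|\nabla u_0-\xi|\le\delta|Q|$.

Given at most $M\geq1$ sensors, divide $Q$ into at least $2M$ congruent cubes of side $\ell\simeq M^{-1/d}$. At least half of the open cubes contain no sensor. Let $w$ be the sum of the bumps $\ell\phi((x-z_j)/\ell)$ over those cubes, and put $b=c\,\ell^m\,\xi\cdot\nabla w$.

For small $c$, the coefficient $a=1+b$ lies in $\mathcal K^m$ and has the same sensor values as $1$. If $\delta$ is small in terms of $\phi$ and $\xi$, then
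$$\int a\nabla(u_0-\mathcal S(a))\cdot\nabla w=\int b\,\nabla u_0\cdot\nabla w\ge c\,\ell^m .$$
Since $\|\nabla w\|\le C$, accuracy $\varepsilon$ requires $\varepsilon\ge cM^{-m/d}$. A network reads at most as many sensors as it has nonzero weights. ∎

## 6. Construction of the networks

**Proposition 6.** *Let $(\mathrm{Id},f)\in\mathcal D$, $n\ge3+\log(1/h)$, and $r=n^d(\log n)^{d-1}$. There is a DeepONet with error at most $e^{-n}$ on $\mathcal K^\omega$ that has $O(h^{-d}n^d)$ sensors, $O(h^{-d}r)$ trunk functions, and size*
$$O\big(\min\{h^{-2d}nr^2,\ h^{-d}n^{2d+4}\}\big).$$

We choose parameters one after another. A quantity is *moderate* if it is at most $e^{Cn}$, with $C$ depending on the choices already made. For example, $C_h$ is moderate. An error is *negligible* if the current choice can make it at most $e^{-C'n}$ for any prescribed $C'$, changing only the constants in the size bounds. Each negligible error below is amplified only by moderate factors fixed before it.

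### 6.1 The trunk

We glue local approximations with a thin partition of unity, in the manner of [14]. Let $\eta=e^{-C_1n}$. For a chamber $\sigma$ with barycentric coordinates $\mu_0,\dots,\mu_d$, put
$$\psi_\sigma=\min\big\{1,(1+\eta^{-1}\min_k\mu_k)_+\big\}.$$
For each facet $E=\sigma\cap\{\mu_k=0\}$ contained in $\partial\Omega$, put $\psi_E=\psi_\sigma\,(1-|\mu_k|/\eta)_+$.

List all the $\psi_E$ first and then all the $\psi_\sigma$, and set $\chi_i=\psi_i\prod_{j<i}(1-\psi_j)$. Only $O(1)$ factors matter in each product. The $\chi_i$ sum to $1$ on $\overline\Omega$, and each $\chi_\sigma$ vanishes on $\partial\Omega$. Their gradients are $O((\eta h)^{-1})$ and vanish outside sets of volume $O(\eta)$.

Let $H_\sigma$ be the affine contraction $\mu_k\mapsto(\mu_k+2\eta)/(1+2(d+1)\eta)$. It maps $\operatorname{supp}\psi_\sigma$ into $\sigma_\eta=\{\min_k\mu_k\ge\eta/2\}$ and moves these points by $O(\eta h)$. We claim that
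$$\Big\|\nabla\Big(u-\sum_\sigma\chi_\sigma\,(u\circ H_\sigma)\Big)\Big\|\le C_h\eta^c.\tag{18}$$
The difference equals $\sum_E\chi_Eu+\sum_\sigma\chi_\sigma(u-u\circ H_\sigma)$. Extend $u$ by zero. There are three kinds of terms.

1. The term $\nabla(\chi_Eu)$ is bounded by $|\nabla u|+C|u|/\operatorname{dist}(\cdot,\partial\Omega)$ and is supported on a set of volume $O(\eta)$. Hardy's inequality in $L^{2+\gamma}$, Hölder's inequality and (2) give $O(\eta^c)$.
2. For $(u-u\circ H_\sigma)\nabla\chi_\sigma$, integration along segments gives $\|u-u\circ H_\sigma\|_{L^{2+\gamma}(\operatorname{supp}\psi_\sigma)}\le C\eta h$. Hölder's inequality again gives $O(\eta^c)$.
3. For $\chi_\sigma\nabla(u-u\circ H_\sigma)$, let $\delta\ge\eta$. The set $\{\min_k\mu_k\le\delta\}$ contributes $O(\delta^c)$ by (2). On its complement, Theorem 1 bounds the first two Cartesian derivatives of $u$ by $C_h\delta^{-C}$, so the contribution is at most $C_h\eta\delta^{-C}$. Take $\delta$ to be a small power of $\eta$.

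This proves (18). Fix $C_1$ so that its right side is at most $e^{-n}/2$.

On $\sigma_\eta$, the $\lambda_{v_i}$ and their consecutive differences are at least $c\eta$. Hence $y(\sigma_\eta)$ lies in $\mathcal Q_T=[0,T]^{d-1}\times[0,1]$, at distance at least $c\eta$ from its boundary, for some power of two $T=O(n)$.

By (15), for some $p=O(n)$, the continuous piecewise interpolant
$$I_pu=\sum_\nu u(x_{\sigma\nu})\,\phi_\nu$$
has negligible error in $W^{1,\infty}(\mathcal Q_T)$. It has $O(r)$ nodes $x_{\sigma\nu}$ and tensor product nodal functions $\phi_\nu$.

Next, interpolate $\log x$ and $1/x$ with degree $O(n)$ on the $O(n)$ intervals $[2^{-j-1},2^{-j}]$ covering $[c\eta,1]$. Substituting these interpolants in the definition of $y$ gives a map $\tilde y_\sigma:\sigma_\eta\to\mathcal Q_T$ that is negligibly close to $y$ in $W^{1,\infty}$. Define the trunk functions
$$\varphi_{\sigma\nu}=\chi_\sigma\cdot(\phi_\nu\circ\tilde y_\sigma\circ H_\sigma)\in H^1_0(\Omega).$$
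Their norms are moderate.

Write $(I_pu)(\tilde y_\sigma)-u(y)=(I_pu-u)(\tilde y_\sigma)+\big(u(\tilde y_\sigma)-u(y)\big)$. Since $\|u\|_{C^2(\mathcal Q_T)}$ is moderate, both terms are negligible in $W^{1,\infty}(\sigma_\eta)$. With (18), we can arrange that
$$\Big\|\nabla\Big(u-\sum_{\sigma,\nu}u(x_{\sigma\nu})\varphi_{\sigma\nu}\Big)\Big\|\le\tfrac34e^{-n}.\tag{19}$$

These functions are represented exactly by a network. ReLU layers compute maxima and minima, $\mathrm{ReLU}^2$ layers compute products, and both can pass on a value with $O(1)$ weights. A continuous piecewise polynomial is a sum of polynomials of clipped arguments, each evaluated by Horner's rule.

Per chamber, $\tilde y_\sigma$ costs $O(n^2)$ weights. The $O(n\log n)$ univariate nodal functions have at most two nonzero pieces each, so they cost $O(n^2\log n)$ in total. The final products cost $O(r)$. The trunk therefore has size $O(h^{-d}r)$.

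### 6.2 The branch

By (19), it suffices to compute the values $u(x_{\sigma\nu})$ with negligible error. By (2), we may instead compute the averages $\ell_{\sigma\nu}(u)$ over balls of radius $e^{-Cn}\le h$ about these points. These functionals have moderate norm.

We use a Richardson iteration, as in [13], but run it on gradient fields. For $\mathbf w\in L^2(\Omega)^d$, define $\Gamma\mathbf w\in H_0^1(\Omega)$ by
$$\int\nabla\Gamma\mathbf w\cdot\nabla v=\int\mathbf w\cdot\nabla v\qquad(v\in H_0^1(\Omega)).$$
Then $\nabla\Gamma$ is an orthogonal projection. Put $\mathbf g=\nabla u$ and $b=1-a/R\in[0,1-R^{-2}]$. We have
$$u=\Gamma\mathbf g,\qquad \mathbf g=\nabla\Gamma(b\,\mathbf g)+\mathbf g_0,\qquad \mathbf g_0=R^{-1}\nabla\mathcal S(1).$$

**Discretization.** Let $\mathcal W$ consist of the fields whose components, on every chamber, are polynomials of coordinate degree at most $p'$ on each dyadic box in $\mathcal Q_{T'}$, and vanish elsewhere. No continuity is imposed. Let $\Pi$ be the $L^2$ projection onto $\mathcal W$.

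For suitable $T',p'=O(n)$, both $\mathbf g-\Pi\mathbf g$ and $b\mathbf g-\Pi(b\mathbf g)$ are negligible. Outside $\mathcal Q_{T'}$, this follows from (2).

Inside $\mathcal Q_{T'}$, it suffices to show that both fields are holomorphic and bounded by $C_he^{CT'}$ on fixed Bernstein polyellipses about the rescaled boxes. For $\mathbf g$, use (15): Cartesian derivatives are combinations of the $\partial_{y_j}$ with coefficients polynomial in $e^{\pm\tau_i}$ and $t$. For $b$, note that $\operatorname{Re}\tau_i\ge-c$ and $|\operatorname{Im}\tau_i|\le c(1+\operatorname{Re}\tau_i)$ keep $e^{-\tau_i}$ within $O(c)$ of $[0,1]$.

On each chamber, $b$ is uniformly analytic in $(t_1,\dots,t_d)\in[0,1]^d$. Interpolation at $O(n^d)$ interior tensor Chebyshev points gives $\tilde b$ with negligible uniform error. These points are the sensors.

The map
$$\Theta\mathbf w=\Pi\nabla\Gamma\,\Pi(\tilde b\,\mathbf w)+\Pi\mathbf g_0$$
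is an $L^2$ contraction with ratio at most $1-R^{-2}/2$, and $\Theta\mathbf g-\mathbf g$ is negligible. Starting from $0$, we reach $\mathbf g$ up to a negligible error in $O(n)$ steps. This remains true, and the iterates remain bounded, if each step has negligible error. We finish by applying the functionals $\ell_{\sigma\nu}\Gamma$.

**Multiplication by $\tilde b$.** Use an orthonormal basis $(\mathbf w_j)$ of $\mathcal W$, chosen chamber by chamber. Products of components have degree at most $2p'$ on each box. Let $y_\nu'$ and $\phi'_\nu$ be the boxwise Chebyshev nodes and Lagrange functions of that degree. For $\mathbf v,\mathbf w\in\mathcal W$,
$$\int\tilde b\,\mathbf v\cdot\mathbf w\,dx=\sum_\nu\omega_\nu\,\mathbf v(y'_\nu)\cdot\mathbf w(y'_\nu),\qquad \omega_\nu=\int\tilde b\,\phi_\nu'\,dx .$$
Thus $\Pi(\tilde b\,\cdot)$ has matrix $\mathsf E^{\top}\operatorname{diag}(\omega)\,\mathsf E$, where the evaluation matrix $\mathsf E$ has one block of order $O(r)$ per chamber. The vector $\omega$ is affine in the sensor values and costs $O(r^2)$ weights per chamber.

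By (11) and polynomial inverse inequalities, $\|\mathsf E\|$ and $\omega$ are moderate. Yarotsky's ReLU network [19] multiplies two numbers in $[-H,H]$ with error $\delta$, using size and depth $O(\log(H^2/\delta))$. Each product therefore costs $O(n)$, including the cost of carrying $\omega$ forward. This part of one step has size $O(h^{-d}r^2)$.

**The global matrices.** Two fixed matrices remain. Both have entries $\ell_i(\Gamma\mathbf w_j)$, where $\ell_i$ is either $v\mapsto\int\nabla v\cdot\mathbf w_i$ or one of the averages. Storing them densely gives total size $O(h^{-2d}nr^2)$, the first bound in Proposition 6.

For the second bound we compress them by the argument of Bebendorf and Hackbusch [5]. Let $Q,Q'$ be cubes of side $\ell\le C$ at $\ell^\infty$-distance at least $3\ell$. If $\mathbf w$ is supported in $2Q'$, then $v=\Gamma\mathbf w$ is harmonic in $4Q\cap\Omega$. Extend $v$ by zero.

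Take equally spaced concentric cubes $2Q=Q_0\subset\dots\subset Q_k=4Q$, and divide each into $(C_3k)^d$ congruent subcubes. If $v$ has mean zero on all these subcubes, Caccioppoli's and Poincaré's inequalities give
$$\|\nabla v\|_{L^2(Q_{j-1})}\le\frac{Ck}{\ell}\|v\|_{L^2(Q_j)}\le\frac C{C_3}\|\nabla v\|_{L^2(Q_j)}.$$
For large $C_3$, it follows that $\|v\|_{H^1(2Q)}\le Ce^{-k}\|\mathbf w\|$ on a subspace of codimension $O(k^{d+1})$. Up to a negligible error, the map $\mathbf w\mapsto v|_{2Q}$ therefore has rank $O(n^{d+1})$.

Assign each matrix index to the centre of its chamber. Use nested dyadic grids with sides ranging from $Ch$ to at least $\operatorname{diam}\Omega$, where $C$ is so large that an index assigned to $Q$ has its support in $2Q$. There are $O(n)$ levels.

Group each pair of indices at the coarsest level at which their cubes are separated as above. Each cube has $O(1)$ partners, since the parent cubes are not separated. The low-rank factors thus have $O(h^{-d}r\,n^{d+1})$ entries per level. Pairs that are never separated contribute $O(h^{-d}r^2)$ entries.

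Each matrix is therefore applied, with negligible error, by two linear layers of size $O(h^{-d}r\,n^{d+2})$. Over $O(n)$ steps, the total is $O(h^{-d}r\,n^{d+3})=O(h^{-d}n^{2d+4})$. This proves Proposition 6. ∎

### 6.3 The upper bounds in Theorem 3

For (a), take $h=1$ and $n=\lceil L\rceil+3$ in Proposition 6.

For (b), take a uniformly shape-regular, quasi-uniform triangulation with $h\simeq c\,\varepsilon^{1/m}$, for instance by edgewise subdivision of a fixed one. Let $a_h$ be the piecewise Lagrange interpolant of $a$ of degree $m$. Let $f_h$ be the $L^2$ projection of $f$ onto discontinuous piecewise polynomials of degree $m-1$. Then
$$\|a-a_h\|_{L^\infty}+\|f-f_h\|_{H^{-1}}\le Ch^m.$$
Replacing $(a,f)$ by $(a_h,f_h)$ therefore changes the solution by at most $\varepsilon/2$.

By norm equivalence for polynomials of fixed degree, the pair $(a_h\mathrm{Id},\,c\,h^{d/2}f_h)$ belongs to $\mathcal D$, for a larger $R$ independent of $h$. Apply Proposition 6 with $n=\lceil CL\rceil$ and rescale the output.

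Each required value of $a_h$ is a linear combination of $O(1)$ values of $a$. This adds one linear layer of size $O(h^{-d}n^d)$. The total size is $O(\varepsilon^{-d/m}L^{2d+4})$. ∎
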